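\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\bX}{\bm X}
\newcommand{\bY}{\bm Y}
\newcommand{\bZ}{\bm Z}
\newcommand{\bT}{\bm T}
\newcommand{\bU}{\bm U}
\newcommand{\bB}{\bm B}
\newcommand{\bQ}{\bm Q}
\newcommand{\bL}{\bm L}
\newcommand{\ba}{\bm a}
\newcommand{\bb}{\bm b}
\newcommand{\bg}{\bm g}
\newcommand{\bu}{\bm u}
\newcommand{\by}{\bm y}
\newcommand{\bxi}{\bm\xi}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\sG}{\mathsf G}
\newcommand{\sK}{\mathsf K}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\MMSE}{\mathrm{MMSE}}
\newcommand{\MSE}{\mathrm{MSE}}
\newcommand{\av}[1]{\langle #1\rangle}

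\title[Beyond the spectral density]{Beyond the spectral density:\\ how much does the noise structure reveal\\ in low-rank matrix estimation?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A rank-one signal is observed through additive rotationally invariant noise. We determine the smallest achievable mean-square error for an \emph{arbitrary} law of the noise eigenvalues, when the prior is smooth and i.i.d.\ and an arbitrarily small amount of side information is available. The answer is a variational formula in which the noise enters through one scalar function. Existing predictions, derived with the replica method for trace ensembles, involve only the limiting spectral density. We prove that their density formula is an upper bound for every noise with that density, and that it is strictly too large when the eigenvalues are deterministic or i.i.d. So the spectral density does not determine the information-theoretic limits. The gain can be algorithmic: when the noise spectrum is known, a polynomial-time post-processing step reduces the error of every approximate message passing algorithm by a constant factor, for every prior. This applies to the orthogonal AMP algorithm that had been proposed as the optimal efficient estimator.
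\end{abstract}

\section{Introduction}

Spiked matrix models are the standard setting for studying the limits of principal component analysis. We consider the recovery of $\bX\in\R^N$ from
\begin{equation}\label{eq:model}
\bY=\sqrt{\lambda_*}\,\frac{\bX\bX^\intercal}{\|\bX\|^2}+\bZ,\qquad \bZ=\bm O\,{\rm diag}(\gamma_1,\dots,\gamma_N)\,\bm O^\intercal ,
\end{equation}
where $\lambda_*>0$ is the signal-to-noise ratio (SNR) and $\bm O$ is a Haar orthogonal matrix. For Gaussian $\bZ$ the minimum mean-square error (MMSE) is known \cite{XXT,LM,BM}. For other spectra, Barbier, Hou, Mondelli and S\'aenz \cite{BHMS} computed the error of estimators that wrongly assume Gaussian noise. The natural benchmark for them is the best estimator that knows the law of $\bZ$, and \cite{BHMS} left the information-theoretic limits of \eqref{eq:model} open.

Later work proposed an answer. The replica method predicts the MMSE when $\bZ$ belongs to a \emph{trace ensemble}, with density proportional to $\exp(-\frac N2{\rm Tr}\,V(\bZ))$ \cite{BCMS,BCMX}. The same fixed point equations govern an orthogonal approximate message passing (OAMP) algorithm for general rotationally invariant noise. Dudeja, Liu and Ma \cite{DLM} proved that this algorithm is optimal in a large class of iterations, and suggested that it may be the best polynomial-time estimator. In all these formulas the noise appears only through the limit $\rho$ of its empirical spectral distribution. The full question therefore has two parts:

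\begin{center}
\textit{What is the best achievable error under general rotationally invariant noise,\\ and is the spectral density all that one needs to know about the noise?}
\end{center}

\subsection{Summary of contributions}

Throughout, the statistician also observes $\bX$ through a Gaussian channel with SNR $t>0$. This SNR can be arbitrarily small. It plays the role of the correlated initialization in \cite{BHMS} and of the side information in \cite{DLM}.

\textbf{Information-theoretic limits.} \emph{(i)} For smooth priors we prove a variational formula for the MMSE and the mutual information, with no assumption on the law of $(\gamma_i)$ (Theorem~\ref{thm:main}). \emph{(ii)} The formula built from $\rho$ is an upper bound on the MMSE of every noise with density $\rho$. The bound is \emph{strict} for deterministic eigenvalues and for i.i.d.\ eigenvalues, at every SNR (Theorem~\ref{thm:price}).

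\textbf{Algorithmic limits.} \emph{(iii)} For deterministic eigenvalues and any prior, every estimator that is stable under small perturbations of the data can be improved by a constant factor in polynomial time (Theorem~\ref{thm:alg}). In particular, OAMP is not the optimal polynomial-time estimator.

\subsection{Related work}

\textbf{Structured noise.} Spectral estimators for \eqref{eq:model} are analyzed in \cite{BGN}, and message passing in \cite{Fan,BHMS,DLM}. The predictions of \cite{BCMS,BCMX} were recently extended to rectangular trace ensembles, again by the replica method \cite{CSBCMZ}. Our results do not contradict these predictions. They show that the restriction to trace ensembles is essential. Rigorous results for related models include linear regression at high temperature \cite{LFSW} and a recent preprint on the orthogonally invariant Ising spin glass \cite{OAI}. There the answer depends only on the limiting spectrum.

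\textbf{Methods.} The form of our formula is the one postulated by Kabashima \cite{Kab} and Reeves \cite{Reeves} for two sources coupled by a Haar matrix. The proof follows the Hamilton--Jacobi approach of Mourrat \cite{Mourrat}. It uses perturbation arguments for overlaps as in \cite{BM}, and a classical type of uniqueness argument for semiconcave solutions \cite{Lions}. Our interpolation runs over the prior and is carried out conditionally on the spectral data, which is why it needs nothing from the eigenvalues. Rank-one perturbations of Poisson spectra have been studied in quantum chaos \cite{BGS}, and Theorem~\ref{thm:alg} uses a form of the eigenvector-eigenvalue identity \cite{DPTZ}.

\section{Setup of the problem}

\subsection{Preliminaries}

Let $P$ be a law on $\R$ with second moment $1$. We write $I_P(u)$ and $m_P(u)$ for the mutual information and the MMSE of the channel $\sqrt u\,X+g$, with $X\sim P$ and $g\sim\cN(0,1)$. For the Gaussian prior the former is $I_0(u):=\frac12\log(1+u)$. For the uniform prior on $\{\pm1\}$ we write $I_\pm$ and $m_\pm$.

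Set $\theta:=\sqrt{\lambda_*}$. For a compactly supported density $\rho$, let $H_\rho(z):=\int\rho(d\gamma)/(z-\gamma)$ and
\begin{equation}\label{eq:phi}
\phi(x):=|1-\theta H_\rho(x+i0)|^2,\qquad m_\rho(s):=\int\frac{\rho(dx)}{s+\phi(x)},\qquad \iota_\rho(s):=\frac12\int_0^s m_\rho(v)\,dv .
\end{equation}

\subsection{Model of low-rank matrix estimation}

The signal $\bX$, the eigenvalues $(\gamma_i)$ and $\bm O$ are independent, and their laws are known. The data are $\bY$ and $\bT=\sqrt t\,\bX+\bg$, where $\bg$ is an independent standard Gaussian vector. We study
\[
\MMSE_N(t):=\frac1N\E\big\|\bX-\E[\bX\mid\bY,\bT]\big\|^2,\qquad
\MSE_N(t):=\frac1{2N^2}\E\big\|\bX\bX^\intercal-\E[\bX\bX^\intercal\mid\bY,\bT]\big\|_{\rm F}^2 .
\]

\begin{assumption}\label{ass:prior}
The entries of $\bX$ are i.i.d.\ with law $P$. This law has second moment $1$ and a positive $C^2$ density $p$, with $\sup|(\log p)''|<\infty$ and $\limsup_{|x|\to\infty}(\log p)'(x)/x<0$.
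\end{assumption}

This covers finite Gaussian mixtures, and any bounded prior convolved with a Gaussian of arbitrarily small variance. The case $P=\cN(0,1)$ gives the spherical spike of \cite{BHMS}. We denote by $J:=\int p'^2/p\in[1,\infty)$ the Fisher information. The next assumption is used only in Theorem~\ref{thm:price}.

\begin{assumption}\label{ass:rho}
The measure $N^{-1}\sum_i\delta_{\gamma_i}$ converges weakly, in probability, to an absolutely continuous probability measure $\rho$ with compact support.
\end{assumption}

\subsection{The spectral channel}

Let $\by$ be the ordered spectrum of $\bY$. Choose $\bU=(\bu_1,\dots,\bu_N)$ uniformly among the matrices of $SO(N)$ with $\bY=\bU{\rm diag}(\by)\bU^\intercal$, and set
\[
\bar\bX:=\sqrt N\,\bX/\|\bX\|,\qquad \bxi:=\bU^\intercal\bar\bX .
\]
The law of $(\by,\bxi)$ does not depend on the prior (Lemma~\ref{lem:reduction}). It is convenient to randomize the length of $\bxi$. Let $\bB:=R\bxi$, with $NR^2\sim\chi^2_N$ independent of $(\by,\bxi)$. The \emph{spectral channel} is the problem of estimating $\bB$ from $\by$ and $\sqrt s\,\bB+\bg$. Let $Q_{\by,s}$ be the law of $\sqrt s\,\bB+\bg$ given $\by$. The \emph{spectral information} is the random function
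\begin{equation}\label{eq:iota}
\iota_N(s):=\frac1N\,\E_R\,\KL\big(\cN(\sqrt s\,R\bxi,\bm I)\,\big\|\,Q_{\by,s}\big),\qquad s\ge0 .
\end{equation}
It depends on $(\by,\bxi)$, and its mean is $N^{-1}I(\bB;\sqrt s\,\bB+\bg\mid\by)$.

Let $\cC$ be the class of continuous nondecreasing functions $\iota$ on $[0,\infty)$ such that $0\le\iota\le I_0$ and $e^{2\iota}$ is concave. The sequence $(\iota_N)$ is always tight for locally uniform convergence, and its limits in law take values in $\cC$ (Lemma~\ref{lem:class}). We allow random limits because the noise may be a mixture of different ensembles.

If the $\gamma_j$ are deterministic, the moduli $z_i:=|\xi_i|$ can be read from the spectrum of $\bY$, and $\iota_N$ is explicit (Lemma~\ref{lem:det}). For distinct $\gamma_j$,
\begin{equation}\label{eq:det}
z_i^2=\frac N\theta\,\frac{\prod_j(y_i-\gamma_j)}{\prod_{j\ne i}(y_i-y_j)},\qquad \iota_N(s)=\frac1N\sum_{i\le N}I_\pm(sz_i^2)+O(N^{-1/2}).
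\end{equation}

\section{Main results: limits of inference}

\subsection{Bayes-optimal estimator}

For $\iota\in\cC$ and $r\ge0$, define
\begin{equation}\label{eq:F}
F(r;t,\iota):=I_P(t+r)+D(r),\qquad D(r):=\sup_{s\ge0}\Big\{\iota(s)-\frac12\log(1+r+s)\Big\}.
\end{equation}
Extend $F$ to $r=\infty$ by its limit, and put $m_P(\infty)=0$. Let $r_-\le r_+$ be the smallest and the largest minimizer of $F(\cdot\,;t,\iota)$ on $[0,\infty]$.

\begin{thm}[Limits of inference for arbitrary rotationally invariant noise]\label{thm:main}
Let Assumption~\ref{ass:prior} hold, and let $(\gamma_i)$ have any law. Consider any subsequence along which $\iota_N$ converges in law, with limit $\iota$. Then, for every $t>0$,
\begin{equation}\label{eq:sandwich}
\E\,m_P(t+r_+)\le\liminf\MMSE_N(t)\le\limsup\MMSE_N(t)\le\E\,m_P(t+r_-).
\end{equation}
For all $t>0$ outside a countable set, $r_-=r_+=:r_*$ almost surely, and with $\eps_*:=m_P(t+r_*)$,
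\begin{equation}\label{eq:mmse}
\MMSE_N(t)\to\E\,\eps_*,\qquad \MSE_N(t)\to\tfrac12\,\E\big[1-(1-\eps_*)^2\big].
\end{equation}
Let $I^{\rm sph}_N$ be the value of $I(\bX;\bY)$ for the Gaussian prior. If it is finite for every $N$, then for all $t\ge0$
\begin{equation}\label{eq:MI}
\frac1N\big(I(\bX;\bY,\bT)-I_N^{\rm sph}\big)\to\E\min_{r}F(r;t,\iota).
\end{equation}
\end{thm}

Where $\iota$ is differentiable, the stationarity equations of \eqref{eq:F} are
\begin{equation}\label{eq:FP}
m_P(t+r)=2\iota'(s)=\frac1{1+r+s}.
\end{equation}
So the problem splits into a scalar channel for the prior and the spectral channel for the noise.

\textbf{Sketch of the proof of Theorem~\ref{thm:main}.} Given $\by$, the matrix $\bU$ is a Haar matrix conditioned on mapping $\bxi$ to $\bar\bX$. We start from a Gaussian signal with side information of SNR $h$, whose free energy is exactly $\iota_N(h)$. We then give the coordinates the prior $P$, one at a time. The block that is still Gaussian is rotationally invariant, so the cost of one replacement depends only on the posterior variance in that block. This variance is proportional to the derivative of the free energy in $h$, and we obtain a Hamilton--Jacobi equation. The inequality $m_P'\le-m_P^2$ makes its Hamiltonian concave, which identifies the solution. The details are in Appendix~\ref{app:bayes}.

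\subsection{The price of knowing only the density}

With $\iota=\iota_\rho$, equations \eqref{eq:FP} are the replica equations of \cite{BCMX} and the fixed point equations of OAMP \cite{DLM}. Indeed, the pre-processing function of \cite{BCMX} equals $1-\phi$ on the support of $\rho$. Let $r_\rho$ be the smallest minimizer of $F(\cdot\,;t,\iota_\rho)$, and define the \emph{density formula} $\MMSE_\rho(t):=m_P(t+r_\rho)$.

\begin{thm}[The density formula is an upper bound, and it can be strict]\label{thm:price}
Let Assumptions~\ref{ass:prior} and~\ref{ass:rho} hold. For all $\lambda_*>0$ and $t>0$,
\[
\limsup_{N\to\infty}\MMSE_N(t)\le\MMSE_\rho(t).
\]
The inequality is strict in each of the following cases:
\begin{itemize}
\item[(a)] the $\gamma_i$ are deterministic;
\item[(b)] the $\gamma_i$ are i.i.d.\ with law $\rho$, whose density is positive and H\"older continuous on some open interval.
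\end{itemize}
\end{thm}

\textbf{Sketch of the proof of Theorem~\ref{thm:price}.} The function $m_\rho$ is the error of a linear estimator in the spectral channel. Hence $\iota'\le\iota_\rho'$, which moves the minimizer of $F$ to the right. The inequality is strict unless $\xi_i$ behaves like an $\cN(0,1/\phi(y_i))$ variable. In case (a) it does not, because $|\xi_i|$ is known. In case (b) the noise eigenvalues do not repel, and close pairs give the law of $\xi_i$ a logarithmic excess of mass near zero. See Appendix~\ref{app:price}.

\subsection{Improving on approximate message passing}

Call an estimator $A=A_N(\bY,\bT)\in\R^N$ \emph{stable} if the following holds. For each $C_0$ there are $C$ and a function $\omega$ with $\omega(0+)=0$, both independent of $N$, such that
\[
\|A(\bY,\bT)-A(\bY',\bT')\|\le\omega(\|\bY-\bY'\|_{\rm op})\,(\sqrt N+\|\bT\|)+C\|\bT-\bT'\|
\]
whenever $\|\bY\|_{\rm op},\|\bY'\|_{\rm op}\le C_0$. This property holds for any fixed number of iterations that combine Lipschitz entrywise maps with multiplications by $\Psi(\bY)$, for continuous functions $\Psi$. It therefore holds for OAMP \cite{DLM}, and for the algorithms of \cite{Fan,BHMS} with Lipschitz denoisers and Onsager coefficients set to their limits.

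\begin{thm}[Stable estimators are suboptimal]\label{thm:alg}
There is a universal nondecreasing function $c:(0,\infty)\to(0,1)$ with the following property. Let the $\gamma_i$ be deterministic and uniformly bounded, and let $t>0$. Let $\bX\neq0$ have any law such that $\|\bX\|^2/N\to1$ in $L^1$. Suppose that $A$ is stable and that $\limsup N^{-1}\E\|\bX-A\|^2\le\eps$ for some $\eps>0$. Then there is a randomized estimator $A^+$, using one call to $A$, one eigendecomposition and polynomially many further operations on real numbers, such that
\[
\limsup_{N\to\infty}\frac1N\E\|\bX-A^+\|^2\le\Big(1-\frac{c(t\eps/4)}3\Big)\eps .
\]
\end{thm}

Discrete priors are allowed here, and the factor does not depend on $\lambda_*$ or on the number of iterations. Suppose that the errors of a class of stable algorithms have a positive infimum. Applying the theorem to a nearly optimal member gives an estimator that beats the whole class.

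\textbf{Sketch of the proof of Theorem~\ref{thm:alg}.} A stable estimator cannot distinguish eigenvectors with nearly equal eigenvalues. In the eigenbasis of $\bY$ its output therefore looks like a multiple of $\bxi$ plus Gaussian noise. By \eqref{eq:det} each $\xi_i$ is known up to its sign, so a $\tanh$ denoiser gains a constant factor. See Appendix~\ref{app:alg}.

\section{Discussion}

\textbf{Same density, different limits.} For the semicircle law, $\phi(x)=1+\lambda_*-\theta x$. Equations \eqref{eq:FP} then reduce to $r=\lambda_*(1-m_P(t+r))$, and the density formula is the known formula of the spiked Wigner model \cite{LM,BM,Mourrat}. By Theorem~\ref{thm:price}, Gaussian noise is least favorable among noises with this density. Drawing the eigenvalues independently from the semicircle law, or fixing them at its quantiles, gives a strictly easier problem. Simulations of this kind are valid tests of state evolution, but their Bayes risk is not the density formula.

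\textbf{Where the information lies.} The gain comes from the spectrum of $\bY$ at the scale of the eigenvalue spacings. It is already present for the uniform prior on the sphere of radius $\sqrt N$. With deterministic eigenvalues, the posterior mean for that prior is $\sum_iz_i\tanh(\sqrt t\,z_i\,\bu_i^\intercal\bT)\,\bu_i$. We expect the gain to disappear if an independent Wigner matrix is added to the noise.

\textbf{What remains open.} Our error formulas need $t>0$. At $t=0$ they give lower bounds, by monotonicity. Theorem~\ref{thm:main} excludes discrete priors, and for those some condition on the noise is needed. For instance, one repeated eigenvalue of $\bZ$ gives an eigenvector of $\bY$ exactly orthogonal to $\bX$, which identifies a binary signal up to sign. Finally, we have not computed $\iota$ in closed form for i.i.d.\ eigenvalues or for general trace ensembles. For the latter, the replica prediction corresponds to $\iota=\iota_\rho$.

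\appendix

\section{Gaussian channels and Haar matrices}

We use the following known facts.

\textbf{(F1)} \cite{GSV,PP,Costa} Let $\bm V\in\R^n$ have finite moments and be observed through $\sqrt s\,\bm V+\bg$, together with side information independent of $\bg$. Let $\bm C$ be the posterior covariance. Let $i(s)$ be the conditional mutual information divided by $n$, and $m(s):=\E\,{\rm Tr}\,\bm C/n$. Then $i'=m/2$ and $m'=-\E\|\bm C\|_{\rm F}^2/n\le-m^2$. In particular $e^{2i}$ is concave.

\textbf{(F2)} \cite{GL,Barron} We have $(J+u)^{-1}\le m_P(u)\le(1+u)^{-1}$. As $u\to\infty$, the difference $I_0(u)-I_P(u)$ increases to $\KL(P\|\cN(0,1))$.

\textbf{(F3)} \cite{Meckes,BBCG} The Haar measure on $SO(n)$ satisfies ${\rm Var}f\le(C/n)\E\|\nabla f\|_{\rm F}^2$. Under Assumption~\ref{ass:prior}, $P$ satisfies a Poincar\'e inequality. Hence products of $P$ and $\cN(0,1)$ satisfy one with a dimension-free constant.

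\textbf{(F4)} \cite{Meckes} Let $\bm v_1,\dots,\bm v_l\in\R^n$ satisfy $(\bm v_i\cdot\bm v_j/n)_{i,j}\to\Sigma$ with $l$ fixed, and let $\bQ$ be Haar on $SO(n)$. Then the first coordinates of $\bQ\bm v_1,\dots,\bQ\bm v_l$ converge jointly in law to $\cN(0,\Sigma)$.

\begin{lemma}\label{lem:reduction}
The pair $(\by,\bxi)$ is independent of $\bX$. Its law does not depend on the prior, and it is invariant under sign changes of the $\xi_i$. Given $(\bX,\by,\bxi)$, the matrix $\bU$ is uniform on $\{\bU\in SO(N):\bU\bxi=\bar\bX\}$.
\end{lemma}

\begin{proof}
For $\bQ\in SO(N)$, the law of $(\by,\bQ\bU)$ given $\bX=\bm x$ is the law of $(\by,\bU)$ given $\bX=\bQ\bm x$, and it depends on $\bm x$ only through its direction. The vector $\bxi$ is unchanged when $\bU$ and $\bX$ are both multiplied by $\bQ$. This shows that the law of $(\by,\bxi)$ given $\bX=\bm x$ does not depend on $\bm x$. Taking $\bQ$ in the stabilizer of $\bm x$ gives the last claim. For the signs, let $\bQ$ be a reflection fixing $\bm x$, and let $\bm S$ flip one coordinate. Replacing $(\bY,\bU)$ by $(\bQ\bY\bQ,\bQ\bU\bm S)$ preserves the law and sends $\bxi$ to $\bm S\bxi$.
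\end{proof}

The matrix $\bU$ is generated from $\bY$ with independent randomness. So we may take the data to be $(\by,\bU,\bT)$.

\begin{lemma}\label{lem:det}
If the $\gamma_j$ are deterministic, then $(z_i)$ is a function of $\by$, computable in polynomial time, and \eqref{eq:det} holds. If some $\gamma_j$ coincide, the first formula is used after cancelling common factors, and $z_i=0$ for the eigenvalues that $\bY$ shares with $\bZ$.
\end{lemma}

\begin{proof}
The matrix determinant lemma gives
\[
\prod_j\frac{x-\gamma_j}{x-y_j}=1+\frac\theta N\sum_i\frac{\xi_i^2}{x-y_i}.
\]
Almost surely $\bX$ has a nonzero component in every eigenspace of $\bZ$. So the eigenvalues of $\bY$ not shared with $\bZ$ are simple, and the shared ones have eigenvectors orthogonal to $\bX$. Taking residues gives $z_i$.

By Lemma~\ref{lem:reduction}, the signs of the $\xi_i$ are independent and uniform given $\by$. Hence $N\iota_N(s)$ is the mutual information between $(R,\bxi)$ and $\bm o:=\sqrt s\,\bB+\bg$ at fixed $\by$. It equals $I(\bxi;\bm o\mid R)+I(R;\bm o)$. The first term is $\E_R\sum_iI_\pm(sR^2z_i^2)=\sum_iI_\pm(sz_i^2)+O(\sqrt N)$, since $I_\pm$ is Lipschitz and $\sum_iz_i^2=N$. The second is at most $I(R;\bm o\mid\bxi)\le\frac12\log(1+sN\,{\rm Var}R)=O(1)$.
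\end{proof}

\section{Proofs for the Bayes-optimal estimator}\label{app:bayes}

Fix $t>0$, and let $h_-:=t/2$ and $h_+:=t+J+1$. Constants $C,c>0$ may depend on $P$, on $t$ and on the parameters $\bar\alpha,\eta$ below, but not on $N$ or on the noise. Let $p_0$ be the standard Gaussian density and $\ell:=p/p_0$. By Assumption~\ref{ass:prior},
\begin{equation}\label{eq:ell}
e^{-C(1+x^2)}\le\ell(x)\le Ce^{(1/2-c)x^2},\qquad |\ell'/\ell|(x)\le C(1+|x|),\qquad \int\ell^{1+c}p_0<\infty .
\end{equation}
We write $\E'$ and ${\rm Var}'$ for expectation and variance given $(\by,\bxi)$, and $\mu_{\by}$ for the law of $\bB$ given $\by$.

\subsection{Interpolating systems}

Let $0\le k\le N$ and $h\ge0$. Put $\sG:=\{k+1,\dots,N\}$ and $M:=N-k$. In \emph{system $k$} the signal $\ba^*$ is independent of $(\by,\bxi)$ and has independent entries, with law $P$ for $i\le k$ and $\cN(0,1)$ for $i\in\sG$. The matrix $\bU\in SO(N)$ is uniform subject to $\bU\bxi=\sqrt N\ba^*/\|\ba^*\|$. The data are $\by$, $\bU$ and $T_i=\sqrt{h_i}\,a_i^*+g_i$, where $h_i=t$ for $i\le k$ and $h_i=h$ for $i\in\sG$. By Lemma~\ref{lem:reduction}, system $N$ is the original model.

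In system $0$, the pair $(\by,\bU^\intercal\ba^*)$ has the law of $(\by,\bB)$, and $\bU$ is Haar and independent of it. The law of $(\by,\bU,\ba^*)$ in system $k$ is obtained from this one by tilting with $\prod_{i\le k}\ell(a_i^*)$. So the posterior average $\av{\cdot}=\av{\cdot}_k$ is the average of $\ba=\bU\bb$ under the measure with normalization
\[
\cZ_k(\bU,\bT):=\int\mu_{\by}(d\bb)\prod_{i\le k}\ell(a_i)\,\exp\Big(-\frac12\sum_{i\le N}(T_i-\sqrt{h_i}\,a_i)^2\Big).
\]
We often use the Nishimori property: given the data, $\ba^*$ is distributed as one more independent sample from the posterior. Define
\[
f(h):=-\frac1N\log\cZ_k-\frac12,\qquad K_k(h):=\E'f(h),
\]
where $h$ varies with $(\ba^*,\bg,\bU)$ held fixed. Then $K_0=\iota_N$. The other endpoint does not depend on $h$, and we write it as $\sK_N(t)$. It satisfies $\E\sK_N(t)-\E\sK_N(0)=I(\bX;\bT\mid\bY)/N$. By (F1), $\E\sK_N$ is concave with derivative $\MMSE_N(t)/2$.

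\begin{lemma}\label{lem:bounds}
Let $\Xi:=1+(\|\ba^*\|^2+\|\bg\|^2)/N$. Uniformly in $k$, $(\by,\bxi)$ and $h\in[h_-,h_+]$,
\[
|f|+|f'|\le C\Xi,\qquad f''\le C\Xi,\qquad {\rm Var}'f\le C/N .
\]
In particular $|K_k|+|K_k'|\le C$ and $K_k''\le C$. Moreover $\E|K_k(h)-\sK_N(t)|\le C\sqrt{M/N}$.
\end{lemma}

\begin{proof}
Under $\mu_{\by}$ we have $\|\bb\|^2\sim\chi^2_N$. Jensen's inequality and \eqref{eq:ell} give $\cZ_k\ge e^{-C(N+\|\bT\|^2)}$. The upper bound in \eqref{eq:ell} gives $\cZ_k\av{e^{c\|\ba\|^2/2}}\le C^N$. Hence, for all $\bU$ and $\bT$, both $|\log\cZ_k|$ and $\av{\|\ba\|^2}$ are at most $C(N+\|\bT\|^2)$. Differentiating under the integral,
\begin{equation}\label{eq:grad}
\|\nabla_{\bT}\log\cZ_k\|\le C(\sqrt N+\|\bT\|),\qquad \|\nabla_{\bU}\log\cZ_k\|_{\rm F}\le C(N+\|\bT\|^2).
\end{equation}
With $\bm\Delta:=(\ba^*-\ba)_{\sG}$,
\begin{equation}\label{eq:fprime}
f'(h)=\frac1{2N}\Big\langle\|\bm\Delta\|^2+\frac{\bg_{\sG}\cdot\bm\Delta}{\sqrt h}\Big\rangle,\qquad f''(h)\le-\frac{\av{\bg_{\sG}\cdot\bm\Delta}}{4Nh^{3/2}} .
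\end{equation}
This gives the first two bounds.

Given $(\by,\bxi,\ba^*,\bg)$, the matrix $\bU$ is uniform on a coset of $SO(N-1)$. By (F3) and \eqref{eq:grad}, the conditional variance of $\log\cZ_k$ is at most $CN\Xi^2$. Let $\Phi(\ba^*,\bg)$ be its conditional mean. When $\ba^*$ moves with velocity $\bm v$, the coset is transported by the infinitesimal rotation $(\bm v\ba^{*\intercal}-\ba^*\bm v^\intercal)/\|\ba^*\|^2$. Thus
\begin{equation}\label{eq:gradPhi}
\|\nabla\Phi\|\le C\sqrt{N\Xi}+CN\Xi/\|\ba^*\| .
\end{equation}
The entries of $\ba^*$ have bounded densities, so $\E\|\ba^*\|^{-4}\le CN^{-2}$ for $N\ge5$. Now (F3) gives ${\rm Var}'\Phi\le CN$, and the variance bound follows.

For the last claim, couple systems $k$ and $N$. Use the same $\bg$ and the same first $k$ entries of the signals $\ba^*$ and $\tilde\ba^*$. Set $\tilde\bU=\bQ\bU$, where $\bQ$ is the plane rotation between the two signal directions. Its angle is at most $C\|\ba^*-\tilde\ba^*\|/\|\ba^*\|$. By \eqref{eq:grad}, replacing $(\bU,\bT)$ by $(\tilde\bU,\tilde\bT)$ changes each of $\log\cZ_k$ and $\log\cZ_N$ by at most $C\sqrt{NM}$ in $L^1$. By Jensen's inequality,
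\[
\log\cZ_k(\bU,\bT)-\log\cZ_N(\bU,\bT)\le C\big(M+\|\bT_{\sG}\|^2+\av{\|\ba_{\sG}\|^2}_k\big).
\]
The right side has mean at most $CM$, by the Nishimori property. The same bound holds at $(\tilde\bU,\tilde\bT)$ with the two systems exchanged. Together these estimates prove the claim.
\end{proof}

\begin{lemma}\label{lem:class}
The sequence $(\iota_N)$ is tight. Let $\iota$ be its limit in law along a subsequence, let $\iota^\circ$ be in the support of the law of $\iota$, and let $L,\delta>0$. There are events $E_N\in\sigma(\by,\bxi)$, with $\liminf\PP(E_N)>0$, such that for large $N$
\[
\sup_{s\le L}\Big|\frac1NI(\bB;\sqrt s\,\bB+\bg\mid\by,E_N)-\iota^\circ(s)\Big|\le\delta .
\]
Here the mutual information is computed under $\PP(\cdot\mid E_N)$. In particular $\iota\in\cC$ almost surely.
\end{lemma}

\begin{proof}
For $k=0$, \eqref{eq:fprime} gives $|\iota_N'(s)|\le C_L/\sqrt s$ on $(0,L]$. Since $\iota_N(0)=0$, tightness follows. Take $E_N:=\{\sup_{s\le L}|\iota_N-\iota^\circ|<\delta/2\}$. Let $Q^E_{\by,s}$ be the analogue of $Q_{\by,s}$ under $\PP(\cdot\mid E_N)$. The mutual information in the statement equals
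\[
N\,\E[\iota_N(s)\mid E_N]-\E[\KL(Q^E_{\by,s}\|Q_{\by,s})\mid E_N].
\]
Since $Q^E_{\by,s}\le Q_{\by,s}/\PP(E_N\mid\by)$, Jensen's inequality bounds the last expectation by $\log(1/\PP(E_N))=O(1)$. This proves the approximation. By (F1), the normalized mutual information belongs to $\cC$, and $\cC$ is closed.
\end{proof}

\subsection{Overlaps and the cavity step}

Let $\bm C$ be the posterior covariance of $\ba_{\sG}$. Define
\[
\bar\eps=\bar\eps_k(h):=\frac{2N}MK_k'(h),\qquad \delta_N(k,h):=\frac{\E\|\bm C\|_{\rm F}^2}{N^2}+\E|f'(h)-K_k'(h)| .
\]
Note that $\bar\eps$ is a function of $(\by,\bxi)$.

\begin{lemma}\label{lem:overlap}
We have $\max_k\int_{h_-}^{h_+}\delta_N(k,h)\,dh\to0$. Consider a sequence $(k_N,h_N)$ with $M\ge\eta N$, $h_N\to h$ and $\delta_N\to0$. Let $\ba^0=\ba^*$, and let $\ba^1,\ba^2,\dots$ be independent posterior samples. With all vectors restricted to $\sG$, we have in probability, for $l\ne l'$,
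\begin{equation}\label{eq:gram}
\frac{\|\bT\|^2}M\to1+h,\qquad\frac{\bT\cdot\ba^l}M\to\sqrt h,\qquad\frac{\|\ba^l\|^2}M\to1,\qquad\frac{\ba^l\cdot\ba^{l'}}M-(1-\bar\eps)\to0 .
\end{equation}
\end{lemma}

\begin{proof}
By (F1), $\int\E\|\bm C\|_{\rm F}^2\,dh\le N$. For the second part of $\delta_N$, let $d^\pm(h)$ be the forward and backward difference quotients of $K_k$ with a small step $\delta$. Lemma~\ref{lem:bounds} also holds on a slightly larger interval. It gives $d^+-C\delta\le K_k'\le d^-+C\delta$. The same inequalities hold for $f'$, up to an error of $\E'$-mean $C\delta+C/(\delta\sqrt N)$. Therefore
\[
\E'|f'-K_k'|\le d^--d^++C\delta+C/(\delta\sqrt N).
\]
Since $K_k$ is Lipschitz, $\int(d^--d^+)\,dh\le C\delta$. Take $\delta=N^{-1/4}$.

The first three limits in \eqref{eq:gram} follow from the Nishimori property and the law of large numbers. Let $\bm m:=\av{\ba_{\sG}}$ and $\eps_N:=1-\|\bm m\|^2/M$. Given the data, $(\ba^l-\bm m)\cdot\bm v$ has second moment at most $\|\bm C\|_{\rm F}\|\bm v\|^2$ for $\bm v\in\{\bm m,\bT\}$. Also $(\ba^l-\bm m)\cdot(\ba^{l'}-\bm m)$ has second moment $\|\bm C\|_{\rm F}^2$. So all these products are $o(N)$ in probability, and $\ba^l\cdot\ba^{l'}/M=1-\eps_N+o(1)$. It follows that $\av{\|\bm\Delta\|^2}=2M\eps_N+o(N)$. Writing $\bg=\bT-\sqrt h\,\ba^*$ on $\sG$, we also get $\av{\bg\cdot\bm\Delta}=-\sqrt h\,M\eps_N+o(N)$. By \eqref{eq:fprime}, $f'=M\eps_N/(2N)+o(1)$. Hence $\eps_N-\bar\eps\to0$.
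\end{proof}

Gram matrices are positive semidefinite. So \eqref{eq:gram}, applied with many samples, forces every limit in law of $\bar\eps$ to lie in $[0,1/(1+h)]$. For $\eps$ in this range, define
\[
\Theta(h,\eps):=I_P(t+r)-I_0(r+h),\qquad r:=\frac1\eps-1-h .
\]
By (F2), $\Theta(h,0)=-\KL(P\|\cN(0,1))$ by continuity. Put $\kappa_P(r):=1/m_P(t+r)-1-r$. By (F1) and (F2), $\kappa_P$ is nondecreasing, with values in $[t,t+J]$. With $m=m_P(t+r)$ and $m'=m_P'(t+r)$,
\begin{equation}\label{eq:Theta}
\partial_\eps\Theta=\frac{\kappa_P(r)-h}2\cdot\frac{1+r+h}{1+r+\kappa_P(r)},\qquad
\partial_\eps^2\Theta=\frac{m'+2m\eps-\eps^2}{2\eps^4}\le-\frac{(m-\eps)^2}{2\eps^4}\le0 .
\end{equation}
Extend $\Theta(h,\cdot)$ to $\R$ by its tangent lines at the two endpoints. On $[h_-,h_+]\times\R$, the function $\Theta$ is then continuous, and it is uniformly Lipschitz and concave in $\eps$. It is nondecreasing in $\eps$ for $h\le t$, and nonincreasing in $\eps$ for $h\ge t+J$.

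\begin{lemma}\label{lem:cavity}
For each $\bar\alpha<1$,
\[
\max_{k\le\bar\alpha N}\int_{h_-}^{h_+}\E\big|N(K_{k+1}(h)-K_k(h))-\Theta(h,\bar\eps_k(h))\big|\,dh\to0 .
\]
\end{lemma}

\begin{proof}
Work in system $k$ and put $j:=k+1$. Let $T_j':=\sqrt t\,a_j^*+g'$, with a fresh standard Gaussian $g'$. Tilting the law by $\ell(a_j^*)$ and replacing $T_j$ by $T_j'$ produces system $k+1$. Moreover $\cZ_{k+1}=\cZ_k\av w$, where
\[
w:=\ell(a_j)\exp\Big(\tfrac12(T_j-\sqrt h\,a_j)^2-\tfrac12(T_j'-\sqrt t\,a_j)^2\Big).
\]
Therefore
\begin{equation}\label{eq:incr}
N(K_{k+1}-K_k)=-\E'\big[(\ell(a_j^*)-1)\log\cZ_k\big]-\E'\big[\ell(a_j^*)\log\av w\big].
\end{equation}
Given $(\by,\bxi)$, the law of system $k$ is invariant when a rotation $\bQ\in SO(M)$ of the coordinates in $\sG$ acts on $\bU$, $\ba^*$, $\bg$ and the posterior samples. This action leaves $\cZ_k$ unchanged.

\emph{Step 1: the first term is $O(N^{-1/2})$.} By this invariance, $\E'[\log\cZ_k\mid\ba^*_{\sG}]=\Psi(\|\ba^*_{\sG}\|^2)$ for some function $\Psi$. By \eqref{eq:gradPhi}, $|\Psi'(v)|\le C(1+N/v)$. Let $S\sim\chi^2_{M-1}$ have density $q$, and set $\tilde\Psi(v):=\E_S\Psi(S+v)$ for $v\ge0$. Integration by parts gives $\tilde\Psi''(v)=-\E_S[\Psi'(S+v)\,q'(S)/q(S)]$. Since $\E(q'/q)^2(S)=1/(2(M-5))$, we get $|\tilde\Psi''|\le CN^{-1/2}$. Up to sign, the first term of \eqref{eq:incr} is $\int\tilde\Psi(x^2)(p-p_0)(x)\,dx$. The densities $p$ and $p_0$ have equal second moments and finite fourth moments. Taylor's formula proves the claim.

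\emph{Step 2: $\log\av w$ is bounded in $L^2$ under the tilted law.} Jensen's inequality gives
\[
\av{\log w}_k\le\log\av w_k\le\av{\log w}_{k+1},
\]
and $|\log w|\le C(1+a_j^2+T_j^2+T_j'^2)$. Under the tilted law, $\av{a_j^2}_{k+1}$ has bounded moments, by the Nishimori property in system $k+1$. So does $\av{a_j^2}_k$, by H\"older's inequality, \eqref{eq:ell} and the Nishimori property in system $k$.

\emph{Step 3: the limit of the second term.} The integrand in the lemma is bounded, by Steps 1 and 2. By Lemma~\ref{lem:overlap}, it suffices to show that it tends to zero along any sequence $(k_N,h_N)$ with $\delta_N\to0$. For this it is enough to prove
\begin{equation}\label{eq:goal}
\E\big[\chi\,\ell(a_j^*)\log\av w\big]+\E\big[\chi\,\Theta(h_N,\bar\eps)\big]\to0
\end{equation}
for every sequence of signs $\chi=\chi_N(\by,\bxi)$. Passing to a subsequence, assume that $h_N\to h$ and that $(\chi,\bar\eps)$ converges in law to $(\chi,\eps)$.

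Apply an independent Haar rotation of $\sG$, and use \eqref{eq:gram} and (F4). Jointly with $(\chi,\bar\eps)$, the sequence $(T_j,a_j^*,a_j^1,a_j^2,\dots)$ converges in finite-dimensional distributions. Given $(\chi,\eps)$, the limit is centered Gaussian, with the covariances in \eqref{eq:gram}. For $\eps>0$ and $r=1/\eps-1-h$, this limit can be realized as follows. Take $a^*\sim\cN(0,1)$, $T=\sqrt h\,a^*+g$ and $V=\sqrt r\,a^*+g''$, with independent standard Gaussian noises. Let $a^1,a^2,\dots$ be independent samples from the law of $a^*$ given $(T,V)$. For $\eps=0$, all the $a^l$ equal $a^*$.

Moments of posterior averages are expectations over several samples. So the posterior law of $a_j$, as a random measure, converges jointly with the other variables to the law of $a^*$ given $(T,V)$. The function $w$ is continuous but unbounded. Its tail is controlled by the Nishimori property:
\[
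\E\Big[\mathbf 1_{|T_j|\le L}\big\langle w\mathbf 1_{|a_j|>L'}\big\rangle\Big]\le\E\Big[\mathbf 1_{|T_j|\le L}\,\ell(a_j^*)e^{g_j^2/2}\mathbf 1_{|a_j^*|>L'}\Big]=\frac{2L}{\sqrt{2\pi}}\,P(|x|>L').
\]
Hence $\av w$ converges jointly in law. For $\eps>0$, and with $T'=\sqrt t\,a^*+g'$, its limit is
\[
\frac{\int p(a)\,e^{-(V-\sqrt ra)^2/2-(T'-\sqrt ta)^2/2}\,da}{\int p_0(a)\,e^{-(V-\sqrt ra)^2/2-(T-\sqrt ha)^2/2}\,da}.
\]
Under the tilt, $a^*\sim P$. The logarithm of the numerator then has mean $-I_P(t+r)-1$. The logarithm of the denominator is a quadratic form in $(V,T)$ plus a constant. Its mean is therefore the same as for Gaussian $a^*$, namely $-I_0(r+h)-1$. So the logarithm of the limit has conditional mean $-\Theta(h,\eps)$. For $\eps=0$ the mean is $\int p\log\ell=-\Theta(h,0)$. Step 2 and \eqref{eq:ell} give uniform integrability, and \eqref{eq:goal} follows.
\end{proof}

\subsection{The Hamilton--Jacobi equation}

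For $r\ge0$, set
\[
W_r(\alpha,h):=\alpha I_P(t+r)+(1-\alpha)I_0(r+h)+D(r),\qquad \eps_r:=\frac1{1+r+h}.
\]
Then $\partial_hW_r=(1-\alpha)\eps_r/2$ and $\partial_\alpha W_r=\Theta(h,\eps_r)$.

\begin{lemma}\label{lem:HJ}
Let $\iota\in\cC$ and $\bar\alpha<1$. Let $u$ be continuous on $[0,\bar\alpha]\times[h_-,h_+]$, with $|\partial_hu|\le C$ and $\partial_h^2u\le C$ in the sense of distributions. Suppose that, for all $\alpha$ and almost all $h$,
\begin{equation}\label{eq:HJ}
u(\alpha,h)=\iota(h)+\int_0^\alpha\Theta\Big(h,\frac{2\,\partial_hu(\alpha',h)}{1-\alpha'}\Big)d\alpha'.
\end{equation}
Then $u(\alpha,h)=\inf_{r\ge0}W_r(\alpha,h)$ for $h\in[t,t+J]$.
\end{lemma}

\begin{proof}
We first check that $\inf_rW_r(0,h)=\iota(h)$ for all $h>0$. The inequality $\ge$ follows from the definition of $D$. For the converse, let $\eps:=2\iota'(h+)$. Since $e^{2\iota}$ is concave with initial slope at most $1$, we have $\eps\in[0,1/(1+h)]$ and $e^{2\iota(s)}\le e^{2\iota(h)}(1+\eps(s-h))$ for all $s\ge0$. If $\eps>0$, then $r=1/\eps-1-h$ gives $1+\eps(s-h)=(1+r+s)/(1+r+h)$, so $W_r(0,h)\le\iota(h)$. If $\eps=0$, let $r\to\infty$.

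Let $\mathsf I:=[3t/4,\,t+J+1/2]$. Let $\omega_\delta$ be a smooth even mollifier supported in $[-\delta,\delta]$ and nonincreasing on $[0,\delta]$. Put $u^\delta:=u*\omega_\delta$, with the convolution taken in $h$, and $\eps^\delta:=2\partial_hu^\delta/(1-\alpha)$. Choose a smooth convex function $b\ge0$ on $\mathsf I$ that vanishes on $[t,t+J]$. All the functions compared below are uniformly Lipschitz in $h$. So we can make $b$ large enough at the endpoints of $\mathsf I$ that the extrema below are interior. The monotonicity of $\Theta$ gives
\begin{equation}\label{eq:barrier}
\Theta(h,\eps+xb'(h))\le\Theta(h,\eps)\le\Theta(h,\eps-xb'(h))\qquad\text{for all }x\ge0 .
\end{equation}
By \eqref{eq:HJ}, $\partial_\alpha u^\delta$ is bounded and Lipschitz in $h$, for fixed $\delta$. The extrema over $h$ below are thus Lipschitz in $\alpha$. For almost every $\alpha$, their derivative is the partial derivative at any extremal point.

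\emph{Upper bound.} By concavity and continuity of $\Theta$, we have $\partial_\alpha u^\delta\le\Theta(h,\eps^\delta)+o_\delta(1)$ uniformly. At a maximum in $h$ of $u^\delta-W_r-b$, we have $\eps^\delta=\eps_r+2b'/(1-\alpha)$. By \eqref{eq:barrier}, $\partial_\alpha u^\delta\le\partial_\alpha W_r+o_\delta(1)$ there. The maximum is at most $o_\delta(1)$ at $\alpha=0$, hence for all $\alpha$. Letting $\delta\to0$ gives $u\le W_r$ on $[t,t+J]$.

\emph{Lower bound.} Fix $\eta>0$. By compactness there are $r_1,\dots,r_n$ with $\min_iW_{r_i}(0,\cdot)\le\iota+\eta$ on $\mathsf I$. Let
\[
V:=-\beta^{-1}\log\sum_{i\le n}e^{-\beta W_{r_i}},\qquad \eps_V:=2\partial_hV/(1-\alpha).
\]
The derivatives of $V$ are averages of those of the $W_{r_i}$, with common weights. Concavity of $\Theta$ gives $\partial_\alpha V\le\Theta(h,\eps_V)$. At a minimum in $h$ of $u^\delta-V+b$, we have $\eps^\delta=\eps_V-2b'/(1-\alpha)$. By \eqref{eq:barrier}, $\Theta(h,\eps^\delta)\ge\partial_\alpha V$ there.

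At this point we also have $\partial_h^2u^\delta\ge-C_\beta$, with $C_\beta$ independent of $\delta$. Since $\partial_h^2u\le C$, the total variation measure satisfies $(|\partial_h^2u|*\omega_\delta)(h)\le C_\beta+2C$. Using $\int_x^\delta\omega_\delta\le\delta\,\omega_\delta(x)$ for $x\ge0$, we get
\[
\int\omega_\delta(x)\,\big|\partial_hu(\alpha,h-x)-\partial_hu(\alpha,h+)\big|\,dx\le\delta\,(C_\beta+2C).
\]
So at this point $\partial_\alpha u^\delta=\Theta(h,\eps^\delta)+o_\delta(1)\ge\partial_\alpha V-o_\delta(1)$. The minimum is at least $-\eta-o_\delta(1)$ at $\alpha=0$, hence for all $\alpha$. Letting $\delta\to0$ gives $u\ge V-\eta\ge\inf_rW_r-\eta-\beta^{-1}\log n$ on $[t,t+J]$. Let $\beta\to\infty$, and then $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

By Skorokhod's theorem, we may realize the pairs $(\by,\bxi)$ on one probability space so that $\iota_N\to\iota$ almost surely. Fix $\bar\alpha<1$ and set $u_N(\alpha,h):=K_{\lfloor\alpha N\rfloor}(h)$. Sum Lemma~\ref{lem:cavity} over $k$. Every subsequence then has a further subsequence along which, almost surely,
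\[
\sup_{\alpha\le\bar\alpha}\int_{h_-}^{h_+}\Big|u_N(\alpha,h)-\iota_N(h)-\int_0^\alpha\Theta\Big(h,\frac{2\,\partial_hu_N(\alpha',h)}{1-\alpha'}\Big)d\alpha'\Big|\,dh\to0 .
\]
Fix such a realization. The inner integrand is bounded, and $u_N$ is uniformly Lipschitz in $h$. So $(u_N)$ is asymptotically equicontinuous. Let $u$ be a uniform limit point. The bound $\partial_h^2u_N\le C$ implies $\partial_hu_N\to\partial_hu$ almost everywhere. Hence $u$ satisfies \eqref{eq:HJ}, and Lemma~\ref{lem:HJ} identifies it. We conclude that $u_N(\bar\alpha,t)\to\inf_rW_r(\bar\alpha,t)$ in probability.

By (F2), $|W_r(\bar\alpha,t)-F(r;t,\iota)|\le C(1-\bar\alpha)$ uniformly in $r$. Combine this with the last claim of Lemma~\ref{lem:bounds}, and let $\bar\alpha\to1$. Since $\sK_N$ is bounded,
\begin{equation}\label{eq:conv}
\sK_N(t)\to\sK(t):=\inf_{r\ge0}F(r;t,\iota)\qquad\text{in }L^1,\text{ for every }t>0 .
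\end{equation}

\emph{The MMSE.} For each $s$, the function $r\mapsto I_P(t+r)+\iota(s)-I_0(r+s)$ is continuous on $[0,\infty]$. So its supremum over $s$ is lower semicontinuous. At $r=\infty$ this supremum equals $\iota(\infty)-\KL(P\|\cN(0,1))$. This value is $\lim_{r\to\infty}F$, because $D(r)\le\iota(\infty)-I_0(r)$. Thus $F$ attains its minimum on $[0,\infty]$. Also $\partial_tF=m_P(t+r)/2$ is jointly continuous. By the envelope theorem, the concave function $\sK$ has left derivative $m_P(t+r_-)/2$ and right derivative $m_P(t+r_+)/2$.

The functions $\E\sK_N$ are concave and converge to $\E\sK$, which proves \eqref{eq:sandwich}. The limit $\E\sK$ is differentiable outside a countable set. At its points of differentiability $r_-=r_+$ almost surely, because $m_P$ is strictly decreasing.

\emph{The matrix error.} The bounds on $f$ in Lemma~\ref{lem:bounds}, and Lemma~\ref{lem:overlap}, also hold in system $N$ with $t$ in place of $h$ and all $N$ coordinates in place of $\sG$. The proofs are the same. So $\ba^1\cdot\ba^2/N-(1-2\sK_N'(t))\to0$ in measure, for $dt\times\PP$ on compact intervals. By \eqref{eq:conv} and the bound $\sK_N''\le C$, also $2\sK_N'(t)\to\eps_*$ in measure. The overlap has bounded moments, and
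\[
\MSE_N(t)=\tfrac12\big(1-\E\av{(\ba^1\cdot\ba^2/N)^2}\big)+o(1).
\]
So the second limit in \eqref{eq:mmse} holds in measure in $t$. Both sides are monotone in $t$, hence it holds outside a countable set.

\emph{The mutual information.} If $I_N^{\rm sph}<\infty$, then $\mu_{\by}$ has a density $\varrho_{\by}$ with respect to $\cN(0,\bm I)$. This density depends only on the direction of its argument, and $I_N^{\rm sph}=\E\log\varrho_{\by}(\bxi)$. Given $(\bX,\by)$, the matrix $\bU$ has density $\varrho_{\by}(\bU^\intercal\bX)$ with respect to Haar measure. Changing variables,
\[
\cZ_N=\int\varrho_{\by}(\bU^\intercal\ba)\,e^{-\|\bT-\sqrt t\ba\|^2/2}\,P^{\otimes N}(d\ba).
\]
Therefore $I(\bX;\bY,\bT)=I_N^{\rm sph}+N\,\E\sK_N(t)$, and \eqref{eq:MI} follows from \eqref{eq:conv}. Both sides are $\frac12$-Lipschitz in $t$, which covers $t=0$. \qed

\section{Proofs for the density formula}\label{app:price}

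\subsection{A scalar bound for the spectral channel}

Under Assumption~\ref{ass:rho}, the empirical law of $\by$ converges to $\rho$, by interlacing. The spectral measure of $\bZ$ in the direction of $\bX$ also converges to $\rho$. By the Sherman--Morrison formula, $N^{-1}\sum_i\xi_i^2\delta_{y_i}$ then converges weakly, in probability, to the probability measure $\nu$ with $H_\nu=H_\rho/(1-\theta H_\rho)$. Taking imaginary parts shows that the absolutely continuous part of $\nu$ is $\rho/\phi$; compare \cite[Lemma 1]{DLM}. In particular $\int\rho/\phi\le1$. Since also $m_\rho'\le-m_\rho^2$, we have $\iota_\rho\in\cC$.

\begin{lemma}\label{lem:scalar}
Let $E_N\in\sigma(\by,\bxi)$ satisfy $\liminf\PP(E_N)>0$. Let $\zeta_1,\dots,\zeta_N$ be real functions of $\by$, and let $\mathsf i$ be an independent uniform index. Suppose that, conditionally on $E_N$, the triple $(y_{\mathsf i},\zeta_{\mathsf i},B_{\mathsf i})$ converges in law to $(x,\zeta,B)\sim\pi$. Let $m_\pi(s)$ be the MMSE of $B$ given $(x,\zeta,\sqrt sB+g)$. Let $m_N(s)$ be the normalized MMSE of the spectral channel under $\PP(\cdot\mid E_N)$. Then for all $s>0$
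\[
\limsup m_N(s)\le m_\pi(s)\le m_\rho(s).
\]
The second inequality is strict unless $B\sim\cN(0,1/\phi(x))$ given $(x,\zeta)$, almost surely.
\end{lemma}

\begin{proof}
Let $o_i:=\sqrt sB_i+g_i$. Estimate $B_i$ by $o_i/\sqrt s-\psi(y_i,\zeta_i,o_i)$, with $\psi$ bounded and continuous. The squared error $(g_i/\sqrt s-\psi)^2$ is uniformly integrable, so its mean converges to the corresponding mean under $\pi$. The infimum of this limit over $\psi$ is $m_\pi(s)$.

Under $\pi$ we have $x\sim\rho$. By Fatou's lemma, $\E_\pi[B^2\mid x]\,\rho(dx)\le\nu(dx)$. The left side is absolutely continuous, so $\E_\pi[B^2\mid x]\le1/\phi(x)$. Thus the estimator $\sqrt s\,o/(s+\phi(x))$, where $o=\sqrt sB+g$, has error at most $m_\rho(s)$. If $m_\pi(s)=m_\rho(s)$, this estimator is the posterior mean. By Tweedie's formula, the density of $o$ given $(x,\zeta)$ then has logarithmic derivative $-o/(1+s/\phi(x))$. So $o$ is conditionally $\cN(0,1+s/\phi(x))$, and $B$ is conditionally $\cN(0,1/\phi(x))$.
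\end{proof}

\begin{lemma}\label{lem:nongauss}
Take $E_N$ to be the whole space. Take $\zeta_i=z_i$ in case (a), and $\zeta_i=0$ in case (b). Then every limit law $\pi$ satisfies $m_\pi(s)<m_\rho(s)$ for all $s>0$.
\end{lemma}

\begin{proof}
Since $R\to1$, we may replace $B_{\mathsf i}$ by $\xi_{\mathsf i}$. In case (a) we have $|B|=\zeta$ under $\pi$. So $B$ is not conditionally a nondegenerate Gaussian.

In case (b), choose compact intervals $\mathsf I_1\subset{\rm int}\,\mathsf I_0$ of positive length, inside the interval of the hypothesis. By H\"older continuity, $\phi$ is bounded on $\mathsf I_0$. So the Gaussian law of Lemma~\ref{lem:scalar} gives mass $O(\eta)$ to the closed set $\{x\in\mathsf I_0,\,|B|\le\eta\}$. It suffices to show that, for small $\eta$,
\begin{equation}\label{eq:smallball}
\liminf_N\PP\big(y_{\mathsf i}\in\mathsf I_0,\ |\xi_{\mathsf i}|\le\eta\big)\ge c\,\eta\log(1/\eta).
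\end{equation}
In the eigenbasis of $\bZ$, the direction of $\bX$ is that of a standard Gaussian vector $\bm G$, independent of $(\gamma_j)$. An eigenvalue $x$ of $\bY$ and the corresponding entry $\xi$ of $\bxi$ satisfy
\begin{equation}\label{eq:secular}
\sum_j\frac{G_j^2}{x-\gamma_j}=\frac{\|\bm G\|^2}\theta,\qquad \xi^2=\frac{N\|\bm G\|^2}{\theta^2\sum_jG_j^2/(x-\gamma_j)^2}.
\end{equation}
Here the $\gamma_j$ are not ordered. Fix $\gamma_1\in\mathsf I_1$. Let $\mathcal E$ be the event that $|\gamma_j-\gamma_1|>2/N$ for all $j\ge3$, that $\sum_{j\ge3}G_j^2\le2N-5$, and that
\[
\sup_{x\in[\gamma_1,\gamma_1+1/N]}\Big|\sum_{j\ge3}\frac{G_j^2}{x-\gamma_j}\Big|\le LN .
\]
The first condition has probability bounded below. Conditionally on it, the terms of the last sum are i.i.d. At $x=\gamma_1$ the sum has mean $O(N)$, by H\"older continuity, and variance $O(N^2)$. Its oscillation in $x$ is at most $2N^{-1}\sum_{j\ge3}G_j^2/(\gamma_1-\gamma_j)^2$, which has mean $O(N)$. So $\PP(\mathcal E\mid\gamma_1)\ge c$ for a large fixed $L\ge1$.

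Now suppose that $\mathcal E$ holds, that $\gamma_2=\gamma_1+v/N$ with $0<v\le1/(2L)$, and that $|G_1|\le1\le|G_2|\le2$. Then $\bY$ has exactly one eigenvalue $x\in(\gamma_1,\gamma_2)$. The first equation in \eqref{eq:secular} gives
\[
\frac{G_1^2}{x-\gamma_1}\ge\frac Nv-LN\ge\frac N{2v}.
\]
Hence $G_1^2/(x-\gamma_1)^2\ge N^2/(4v^2G_1^2)$, and the second equation gives $\xi^2\le8v^2G_1^2/\theta^2$. The probability that all these conditions hold, with $\gamma_1\in\mathsf I_1$ and $|\xi|\le\eta$, is at least
\[
\frac cN\int_0^{1/(2L)}\PP\Big(|G_1|\le\min\Big\{1,\frac{\theta\eta}{\sqrt8\,v}\Big\}\Big)\,dv\ge\frac{c'}N\,\eta\log(1/\eta).
\]
The same holds for each of the $N(N-1)$ ordered pairs of indices, and different pairs produce different eigenvalues of $\bY$. Dividing the expected count by $N$ proves \eqref{eq:smallball}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:price}}

Pass to a subsequence that attains $\limsup\MMSE_N(t)$ and along which $\iota_N$ converges in law to $\iota$. Below, $\iota'$ is the left derivative. Apply Lemma~\ref{lem:scalar}, with $\zeta_i=0$, to the events of Lemma~\ref{lem:class}. By (F1), the increments of every function in the support of $\iota$ are at most those of $\iota_\rho$. So $2\iota'\le m_\rho$ on $(0,\infty)$, almost surely.

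Define
\[
\kappa_\iota(s):=\frac1{2\iota'(s)}-1-s,\qquad\sigma_\iota(r):=\inf\{s>0:\kappa_\iota(s)\ge r\}\in[0,\infty].
\]
Write $\kappa_\rho$ and $\sigma_\rho$ when $\iota=\iota_\rho$. Since $\iota\in\cC$, the function $\kappa_\iota$ is nonnegative, nondecreasing and left-continuous. The function $s\mapsto\iota(s)-I_0(r+s)$ increases on $(0,\sigma_\iota(r))$ and does not increase afterwards. So the convex function $D$ has derivative $-1/(2(1+r+\sigma_\iota(r)))$ almost everywhere. Hence, for almost all $r$,
\begin{equation}\label{eq:Fprime}
2\,\partial_rF(r;t,\iota)=\frac1{1+r+\kappa_P(r)}-\frac1{1+r+\sigma_\iota(r)} .
\end{equation}
The function $\kappa_\rho$ is finite and continuous on $(0,\infty)$, so $\sigma_\rho(r)\to\infty$ as $r\to\infty$. Since $\kappa_P\le t+J$, \eqref{eq:Fprime} shows that $r_\rho<\infty$.

We have $\kappa_\iota\ge\kappa_\rho$, and so $\sigma_\iota\le\sigma_\rho$. By \eqref{eq:Fprime}, $F(\cdot\,;t,\iota)-F(\cdot\,;t,\iota_\rho)$ is nonincreasing. Thus $F(r;t,\iota)>F(r_\rho;t,\iota)$ for all $r<r_\rho$, which means $r_-\ge r_\rho$. The upper bound now follows from \eqref{eq:sandwich}.

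For strictness, let $s_0:=\kappa_P(r_\rho)>0$. We claim that $\kappa_\rho(s_0)\ge r_\rho$. Otherwise $r_\rho>0$ and, by continuity, $\sigma_\rho(r)>s_0\ge\kappa_P(r)$ for $r$ slightly below $r_\rho$. By \eqref{eq:Fprime}, this contradicts the minimality of $r_\rho$.

In cases (a) and (b), pass to a further subsequence with a limit law $\pi$. The function $m_\pi$ is continuous on $(0,\infty)$. So Lemmas~\ref{lem:scalar} and~\ref{lem:nongauss} give $2\,\E\iota'(s_0)\le m_\pi(s_0)<m_\rho(s_0)$. With positive probability, therefore, $\kappa_\iota(s_0)>\kappa_\rho(s_0)\ge r_\rho$. On this event, left-continuity gives $\sigma_\iota(r)<s_0\le\kappa_P(r)$ for $r$ slightly above $r_\rho$. By \eqref{eq:Fprime}, $r_\rho$ is not a minimizer of $F(\cdot\,;t,\iota)$, and so $r_->r_\rho$. Since $m_P$ is strictly decreasing, \eqref{eq:sandwich} gives the strict inequality. \qed

\section{Proofs for the efficient estimator}\label{app:alg}

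\subsection{The gain of a binary denoiser}

Let $\psi(v):=v\,m_\pm(v)$. This function is continuous and tends to $0$ at infinity. It satisfies $\psi(v)<v/(1+v)$ for $v>0$, because the posterior mean of a sign is not linear. Let $\hat\psi$ be its least concave majorant on $[0,\infty)$, and let $v_0$ be a maximizer of $\psi$. On $[0,v_0]$, each value of $\hat\psi$ is a convex combination of two values of $\psi$. Beyond $v_0$, the function $\hat\psi$ is constant and less than $1$. Since $v/(1+v)$ is concave and increasing, $\hat\psi(v)<v/(1+v)$ for all $v>0$. Therefore
\begin{equation}\label{eq:c}
c(u):=1-\sup_{v\ge u}\frac{1+v}v\,\hat\psi(v)
\end{equation}
is positive and nondecreasing.

\subsection{The estimator}

The parameters are small $\tau,\delta,\eta>0$, with $\tau<1/2$, and a large $\Lambda$.

\emph{Step 1: split the side information.} Draw a standard Gaussian vector $\tilde\bg$. Set $\bT_1:=\sqrt{1-\tau}\,\bT+\sqrt\tau\,\tilde\bg$ and $\bT_2:=\sqrt\tau\,\bT-\sqrt{1-\tau}\,\tilde\bg$. These are observations of $\bX$ with independent noises, with SNRs $t_1:=(1-\tau)t$ and $\tau t$.

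\emph{Step 2: run $A$ on a rounded matrix.} Define the windows $\mathsf W_l:=\{i:y_i\in[l\delta,(l+1)\delta)\}$. The number of nonempty windows is at most a constant $L_\delta$. Let $n_l:=|\mathsf W_l|$, and let $\bm\Pi_l$ be the corresponding spectral projector. Compute $\hat\bX:=A(\sum_ll\delta\,\bm\Pi_l,\bT_1)$.

\emph{Step 3: calibrate.} Let $\bL_l$ be the orthogonal projection of $\bT_2/\sqrt{\tau t}$ on the span of $\bm\Pi_l\hat\bX$ and $\bm\Pi_l\bT_1$. Compute the $z_i$ by Lemma~\ref{lem:det}, and set
\[
v_l:=\frac1{n_l}\sum_{i\in\mathsf W_l}z_i^2,\qquad e_l:=v_l-\frac{\|\bL_l\|^2}{n_l}.
\]
Call the window \emph{active} if $n_l\ge\eta N$, $v_l\ge\eps/2$ and $\eta\le e_l\le v_l/(1+tv_l/2)$. In that case put $s_l:=1/e_l-1/v_l$, so that $s_l\ge t/2$.

\emph{Step 4: denoise.} On an inactive window, the component of $A^+$ is $\bL_l$. On an active window, let $o_i:=\bu_i^\intercal\bL_l/e_l$. The coordinate of $A^+$ along $\bu_i$ is $z_i\tanh(z_io_i)$ if $z_i\le\Lambda$, and $o_i/s_l$ otherwise.

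\subsection{Proof of Theorem~\ref{thm:alg}}

Here $o(\cdot)$ refers to convergence in probability as $N\to\infty$, with the parameters fixed. We have $\E\|\bX-\bar\bX\|^2/N\to0$, so we may take $\bar\bX$ as the target. By stability,
\begin{equation}\label{eq:base}
\limsup_NN^{-1}\E\|\bar\bX-\hat\bX\|^2\le\eps+\eps',
\end{equation}
where $\eps'\to0$ as $\tau,\delta\to0$.

Let $\bm x_l:=\bm\Pi_l\bar\bX$, so that $\|\bm x_l\|^2=n_lv_l$. Let $\bL_l^\circ$ be the projection of $\bm x_l$ on the span used in Step 3. This span has dimension at most two and is independent of the noise in $\bT_2$. Hence $\|\bL_l-\bL_l^\circ\|=o(\sqrt N)$ and $n_le_l=\|\bm x_l-\bL_l^\circ\|^2+o(N)$. The span contains $\bm\Pi_l\hat\bX$ and all multiples of $\bm\Pi_l\bT_1$. Consequently
\begin{equation}\label{eq:el}
\bar e:=\sum_l\frac{n_l}Ne_l\le\frac{\|\bar\bX-\hat\bX\|^2}N+o(1),\qquad n_le_l\le\frac{n_lv_l}{1+t_1v_l}+o(N).
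\end{equation}
Since $t_1>t/2$, with probability tending to one the upper bound on $e_l$ in Step 3 holds for all windows with $n_l\ge\eta N$ and $v_l\ge\eps/2$. Considering the three other ways for a window to be inactive, and using $e_l\le v_l$ and \eqref{eq:el}, we obtain
\begin{equation}\label{eq:inactive}
\sum_{l\ \rm inactive}\frac{n_l}Ne_l\le\frac{\eta L_\delta}{t_1}+\frac\eps2+\eta+o(1).
\end{equation}

Condition on $\bX$, $\bT_1$, $\bT_2$, $\by$, $\bxi$ and all the $\bm\Pi_l$. This determines $\bL_l$ and $\bL_l^\circ$. By Lemma~\ref{lem:reduction}, the conditional law of $\bU$ is invariant under right multiplication by any rotation of the coordinates in $\mathsf W_l$ that fixes $\bxi$. So the component of $\bU^\intercal\bL_l^\circ$ orthogonal to $\bxi_{\mathsf W_l}$ has a uniformly random direction within the window.

Consider an active window, on which $v_l$, $e_l$ and $s_l$ are bounded above and away from zero. Since $\bL_l^\circ$ is a projection of $\bm x_l$,
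\[
\bL_l^\circ\cdot\bm x_l=\|\bL_l^\circ\|^2=n_l(v_l-e_l)+o(N).
\]
The component of $\bU^\intercal\bL_l^\circ$ along $\bxi_{\mathsf W_l}$ is thus $(1-e_l/v_l+o(1))\bxi_{\mathsf W_l}$. The orthogonal component has squared norm $n_le_l(1-e_l/v_l)+o(N)$. Dividing by $e_l$, we can therefore couple $(o_i)$ with conditionally i.i.d.\ standard Gaussians $(\hat g_i)$ so that
\[
\sum_{i\in\mathsf W_l}\big(o_i-s_l\xi_i-\sqrt{s_l}\,\hat g_i\big)^2=o(N).
\]
The denoisers of Step 4 are uniformly Lipschitz. Under the exact Gaussian channel, their mean-square error is $\psi(s_lz_i^2)/s_l$ for $z_i\le\Lambda$, whatever the sign of $\xi_i$. It is $1/s_l\le2/t$ for the other indices, and there are at most $N/\Lambda^2$ of these in total. We have $s_lv_l\ge t\eps/4$ and $e_l=v_l/(1+s_lv_l)$. With $c:=c(t\eps/4)$, Jensen's inequality and \eqref{eq:c} give
\[
\frac1{s_l}\sum_{i\in\mathsf W_l}\psi(s_lz_i^2)\le\frac{n_l}{s_l}\,\hat\psi(s_lv_l)\le(1-c)\,n_le_l .
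\]
On an inactive window the squared error is $n_le_l+o(N)$. By the law of large numbers and \eqref{eq:inactive},
\[
\frac{\|\bar\bX-A^+\|^2}N\le(1-c)\,\bar e+c\Big(\frac\eps2+\eta+\frac{\eta L_\delta}{t_1}\Big)+\frac2{t\Lambda^2}+o(1).
\]
The left side is uniformly integrable, since $\|A^+\|^2\le C(N+\|\bT_2\|^2)$ for fixed parameters. Take expectations, and use \eqref{eq:base} and \eqref{eq:el}. Choose first $\tau$ and $\delta$, and then $\eta$ and $\Lambda$. The resulting bound can be made arbitrarily close to $(1-c/2)\eps$, and in particular at most $(1-c/3)\eps$. \qed

\end{document}
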